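\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The cost of non-viscosity solutions]{The cost of non-viscosity solutions to Hamilton--Jacobi equations in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cost $\iint|E|^p$ of the control that drives the equation $b_t+f(\nabla b)=\eps\Delta b-E$ along a given trajectory, for a uniformly convex $f$ in any space dimension $d$. For $p\ge 1+d/2$ we prove full $\Gamma$-convergence at the scale $\eps^d$. The limit vanishes exactly on viscosity solutions and is carried by countably many space-time curves, not by shock surfaces. For quadratic $f$ it is explicit. For $p<1+d/2$ no power of $\eps$ singles out the viscosity solutions. The quadratic cost is thus critical in dimension two, where we deduce a large deviations principle, with matching bounds, for the Kardar--Parisi--Zhang equation with weak noise and vanishing viscosity.
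\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Hamilton--Jacobi equation
\begin{equation}\label{e:HJ}
b_t+f(\nabla b)=0,\qquad (t,x)\in(0,T)\times\T^d,
\end{equation}
with a uniformly convex Hamiltonian $f$. The gradient of $b$ solves a system of conservation laws, which is a scalar law when $d=1$. Smooth solutions break down in finite time, and almost everywhere solutions are not unique. The relevant one, the viscosity solution, is the limit as $\eps\to0$ of the solutions to
\begin{equation}\label{e:ctrl}
b_t+f(\nabla b)=\eps\Delta b-E
\end{equation}
with $E=0$. Other trajectories can be reached by switching on the \emph{control} $E$, at the price $J_\eps(b)=\iint|E|^p$. For $p=2$, $\frac12J_\eps$ is the Freidlin--Wentzell action of \eqref{e:ctrl} forced by a weak space-time white noise, that is, of the Kardar--Parisi--Zhang (KPZ) equation. We want to know at which order in $\eps$ the cost distinguishes the viscosity solutions, and what it charges to the other trajectories.

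For $d=1$ and $p=2$ this question was raised by Bellettini, Bertini, Mariani and Novaga \cite{BBMN}, who treat general scalar conservation laws and, in an appendix, \eqref{e:HJ}. There the relevant order is $\eps$, and the candidate limit is the positive part of the entropy production. This is the functional found by Jensen and Varadhan \cite{Je,Va} in the large deviations of the totally asymmetric exclusion process; see \cite{QT} for the full large deviations principle and \cite{Ma} for stochastic conservation laws. The $\Gamma$-liminf inequality is proven in \cite{BBMN} in general, and the $\Gamma$-limsup inequality on a class of regular solutions; see also \cite{Po}. The fine structure of solutions with finite entropy production is studied in \cite{Mar,AMT}, and scalar laws in several dimensions in \cite{BBC}. All these works rest on entropies. When $d\ge2$, equation \eqref{e:HJ} has no such family of entropies and, as far as we know, no $\Gamma$-limit identifying its viscosity solutions was available.

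The picture in fact changes when $d\geq2$. A control of order one in a layer of width $\eps$ around a non-entropic shock costs $\eps$. However, a control acting in a \emph{tube} of radius $\eps$ around a curve already traps the characteristics. It lowers $b$ at a rate of order one and costs only $\eps^d$, and finitely many tubes imitate a shock surface to any precision. Moreover, if the tube is made $n$ times thinner and the control $n^2$ times stronger, the cost of a given decrease of $b$ is multiplied by $n^{2p-d-2}$. This suggests the scale $\eps^d$ and the threshold $p=1+d/2$.

We prove that for $p\ge1+d/2$ the functionals $\eps^{-d}J_\eps$ $\Gamma$-converge, at every point of $L^1_{\rm loc}$, to a functional $K$ whose zeros are the viscosity solutions. To give an idea of $K$, take $f(\xi)=|\xi|^2$ and let $S_\tau$ be the Hopf--Lax semigroup. For a Lipschitz subsolution $b$,
\begin{equation}\label{e:intro}
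\begin{gathered}
K(b)=c_*\int_0^T\!dt\sum_{x\in\T^d}e_b(t,x)^{p-d/2},\\
e_b(t,x)=\varliminf_{\tau\downarrow0}\frac{S_\tau b(t-\tau)(x)-b(t,x)}{\tau}.
\end{gathered}
\end{equation}
Here $e_b$ measures the failure of the viscosity condition, the sum is with respect to the counting measure, and $c_*$ is determined by the sharp Gagliardo--Nirenberg inequality. For general $f$ the power of $e_b$ is replaced by a line energy given by a cell problem. At the threshold, trajectories of finite cost can be discontinuous. Below the threshold, every subsolution can be reached at a cost smaller than any power of $\eps$.

For the quadratic cost the answer thus depends on the dimension. The order is $\eps$ for $d=1$ and $\eps^2$ for $d=2$, while for $d\ge3$ no power of $\eps$ selects the viscosity solutions. In Appendix~\ref{s:A} we use the case $d=2$ to prove a large deviations principle for the KPZ equation.

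Some of the ideas have precedents. Rate functions carried by networks of curves were found by Das, Dauvergne and Vir\'ag \cite{DDV} for the directed landscape and by Verges \cite{Ve} for first-passage percolation. Their relation to entropy production in one space dimension is worked out by Das and Tsai \cite{DT}. The role of bound states in the tails of the KPZ equation is predicted in the physics literature, see \cite{KK}. For $d=1$ it is made rigorous in \cite{GLT,LT}, from which we borrow the use of an $L^2$ estimate after the Cole--Hopf transformation. We do not treat nonconvex Hamiltonians, or coefficients depending on $\nabla b$, both of which are allowed in \cite{BBMN} for $d=1$.

\section{Notation and results}

Let $d\ge1$, $p>1$, $T>0$, and set $\kappa:=p-d/2$. Functions on the unit torus $\T^d$ are identified with periodic functions on $\R^d$. We put $\Omega:=(0,T)\times\T^d$ and $\mc X:=L^1_{\rm loc}(\Omega)$. We assume that $f\in C^\infty(\R^d)$ and that
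\[
2\lambda_0\,\mathrm{Id}\le D^2f\le2\lambda_1\,\mathrm{Id},\qquad 0<\lambda_0\le\lambda_1 .
\]
Replacing $b$ by $b(t,x+t\nabla f(0))+tf(0)$, we may and do suppose $f(0)=0$ and $\nabla f(0)=0$. If $L$ is the Legendre transform of $f$, then
\[
\lambda_0|\xi|^2\le f(\xi)\le\lambda_1|\xi|^2,\qquad \frac{|v|^2}{4\lambda_1}\le L(v)\le\frac{|v|^2}{4\lambda_0}.
\]

\medskip\noindent\textit{Hamilton--Jacobi equation}

We say that $b\in\mc X$ is a \emph{subsolution}, and write $b\in\mc S$, if $b_t+v\cdot\nabla b\le L(v)$ in the sense of distributions for every $v\in\R^d$. For Lipschitz $b$ this means $b_t+f(\nabla b)\le0$ a.e. By Lemma~\ref{l:rep}, a subsolution has a unique lower semicontinuous representative such that
\begin{equation}\label{e:sub}
b(t,x)\le b(s,y)+(t-s)L\Big(\frac{x-y}{t-s}\Big),\qquad 0<s<t<T,\quad x,y\in\R^d .
\end{equation}
We always use this representative. With $S_\tau g(x):=\inf_y\{g(y)+\tau L((x-y)/\tau)\}$, inequality \eqref{e:sub} reads $b(t)\le S_{t-s}b(s)$. The set $\mc V$ of \emph{viscosity solutions} consists of the subsolutions for which equality holds for all $s<t$, see \cite{Li}.

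\medskip\noindent\textit{Parabolic cost functional}

For $\eps\in(0,1]$ let $\mc P_\eps b:=b_t+f(\nabla b)-\eps\Delta b$ and
\[
J_\eps(b):=\int_\Omega|\mc P_\eps b|^p\,dt\,dx,\qquad K_\eps(b):=\eps^{-d}J_\eps(b)
\]
if $b\in C^\infty(\Omega)$. Both are $+\infty$ elsewhere on $\mc X$. We refer to \cite{Br} for $\Gamma$-convergence.

\medskip\noindent\textit{Line energy}

A \emph{control} on $[s,t]\times\R^d$ is a bounded function $E\ge0$ which is Lipschitz on each of finitely many time slabs. For $g$ bounded and Lipschitz, $U^{\eps,E}_{s,t}g$ is the value at time $t$ of the solution to \eqref{e:ctrl} on $\R^d$ with datum $g$ at time $s$. This solution is bounded, has bounded gradient, is classical inside the slabs, and obeys the comparison principle \cite{LSU}. If $g$ is locally Lipschitz and tends to $+\infty$ at infinity, we set $Ug:=\sup_MU(g\wedge M)$.

A \emph{block} of \emph{size} $(\tau,X,A)\in(0,\infty)\times\R^d\times\R$ is a compactly supported control $E$ on $[0,\tau]\times\R^d$ such that
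\begin{equation}\label{e:block}
U^{1,E}_{0,\tau}\big(|\cdot|^2\big)\le A+|\cdot-X|^2 .
\end{equation}
Its \emph{cost} is $k=\iint E^p$. The \emph{line energy} is
\begin{equation}\label{e:Phi}
\Phi(v,a):=\inf\varliminf_{n}\frac{k_n}{\tau_n},
\end{equation}
where the infimum is over the sequences of blocks with $(X_n,A_n)/\tau_n\to(v,a)$. It is the least cost per unit time of moving a minimum of $b$ with velocity $v$ while its value changes at rate at most $a$. We also set
\[
m(\tau,X,A):=\tau\,\Phi(X/\tau,A/\tau).
\]

For $V\ge0$ let $\Lambda(V):=\sup_{\|w\|_2=1}\int_{\R^d}(Vw^2-|\nabla w|^2)$, and define
\[
c_*:=\inf\Big\{\int_{\R^d}V^p\,:\,V\in C_c(\R^d),\ V\ge0,\ \Lambda(V)\ge1\Big\}.
\]
For $\kappa\ge1$ this is Keller's problem \cite{Ke}, which is dual to the sharp Gagliardo--Nirenberg inequality \cite{We,CFL}. One has $c_*=\int Q^{2p'}>0$, where $p'=p/(p-1)$ and $Q$ is the positive radial decaying solution to $-\Delta Q+Q=Q^{2p'-1}$. For $p=2$ this gives $c_*=16/3$ if $d=1$, and $c_*=2\|Q\|_2^2\approx23.4$ if $d=2$.

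\begin{proposition}\label{p:Phi}
Let $\kappa\ge1$. The function $\Phi$ is convex, continuous, nonincreasing in $a$, and
\begin{equation}\label{e:bounds}
c_*\lambda_1^{-d/2}\,[L(v)-a]_+^\kappa\le\Phi(v,a)\le c_*\lambda_0^{-d/2}\,[L(v)-a]_+^\kappa .
\end{equation}
In particular $\Phi(v,a)=c_*[\,|v|^2/4-a]_+^\kappa$ if $f(\xi)=|\xi|^2$.
\end{proposition}

\medskip\noindent\textit{Asymptotic cost}

Given a curve $\gamma$ in $\R^d$, we write $\gamma(s,s']$ for the projection on $\Omega$ of its graph over $(s,s']$.

\begin{definition}\label{d:pay}
A finite positive measure $\mu$ on $\Omega$ \emph{pays for} $b\in\mc S$ if for each $(t,x)\in(0,T)\times\R^d$ there is a curve $\gamma\in H^1_{\rm loc}((0,t];\R^d)$, with $\gamma_t=x$, such that
\begin{equation}\label{e:pay}
m\big(s'-s,\ \gamma_{s'}-\gamma_s,\ b(s',\gamma_{s'})-b(s,\gamma_s)\big)\le\mu\big(\gamma(s,s']\big)
\end{equation}
for all $0<s<s'\le t$. We let $K(b)$ be the infimum of $\mu(\Omega)$ over such measures, and $K(b):=+\infty$ if there is none or if $b\notin\mc S$.
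\end{definition}

For $\mu=0$ these curves are the backward characteristics of a viscosity solution. Our main result is the following.

\begin{theorem}\label{t:main}
Let $p\ge1+d/2$.
\begin{itemize}
\item[(i)] If $b^\eps$ is bounded in $\mc X$ and $K_\eps(b^\eps)$ is bounded as $\eps\to0$, then $b^\eps$ is precompact in $\mc X$.
\item[(ii)] $K_\eps$ $\Gamma$-converges to $K$ on $\mc X$.
\item[(iii)] If $b^\eps\to b$ and $K_\eps(b^\eps)\to K(b)<\infty$, then every vague limit point of the measures $\eps^{-d}|\mc P_\eps b^\eps|^p\,dt\,dx$ pays for $b$, has mass $K(b)$, and is concentrated on the graphs of countably many $H^1_{\rm loc}$ curves.
\item[(iv)] $K(b)=0$ iff $b\in\mc V$. If $K(b)<\infty$ and $s<t$, then
\[
0\le S_{t-s}b(s)-b(t)\le(t-s)^{1-1/\kappa}\big(\lambda_1^{d/2}K(b)/c_*\big)^{1/\kappa}.
\]
\end{itemize}
\end{theorem}

On Lipschitz functions, $K$ can be read off from the pointwise behavior of $b$. Set
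\[
\varphi_b(t,x):=\varliminf_{\tau\downarrow0}\ \min_{v\in\R^d}\Phi\Big(v,\frac{b(t,x)-b(t-\tau,x-\tau v)}{\tau}\Big).
\]

\begin{theorem}\label{t:formula}
Let $p\ge1+d/2$ and let $b\in\mc S$ be locally Lipschitz. Then
\[
K(b)=\int_0^T\!dt\sum_{x\in\T^d}\varphi_b(t,x),
\]
whether or not the two sides are finite. For $f(\xi)=|\xi|^2$ this is \eqref{e:intro}.
\end{theorem}

\begin{example}
Let $f(\xi)=|\xi|^2$. The function $b=\dist(x_1,\mathbb Z)-t$ solves \eqref{e:HJ} a.e. It has a non-entropic shock on $\{x_1=0\}$, where $e_b=1$, and $e_b=0$ elsewhere. For $d=1$ and $p=2$ we get $K(b)=16T/3$. This agrees with formula (2.16) of \cite{BBMN}, whose cost carries an extra factor $1/2$. For $d\ge2$ we get $K(b)=+\infty$.

Let now $d=p=2$ and $h>0$. Take $b=0$ for $t<t_0$ and
\[
b(t,x)=\min\Big\{0,\ -h+\frac{\dist(x,x_0)^2}{4(t-t_0)}\Big\}\qquad\text{for }t>t_0 .
\]
The atom $c_*h\,\delta_{(t_0,x_0)}$ pays for $b$, and Theorem~\ref{t:main}(iv) shows that $K(b)=c_*h$. So in the critical case $b$ can drop instantaneously at a point, at a cost proportional to the drop.
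\end{example}

\medskip\noindent\textit{Other scalings}

The next statement shows that both the scale $\eps^d$ and the restriction on $p$ are forced.

\begin{theorem}\label{t:other}
Let $\alpha>0$. If $p<1+d/2$, or if $\alpha<d$, then $\eps^{-\alpha}J_\eps$ $\Gamma$-converges to the functional equal to $0$ on $\mc S$ and to $+\infty$ elsewhere. If $p\ge1+d/2$ and $\alpha>d$, it $\Gamma$-converges to the functional equal to $0$ on $\mc V$ and to $+\infty$ elsewhere.
\end{theorem}

\medskip\noindent\textit{Large deviations in two dimensions}

Let $d=p=2$ and $b_0\in C^\infty(\T^2)$. Let $W$ be a cylindrical Wiener process on $L^2(\T^2)$ and $\jmath_\delta$ a standard mollifier at scale $\delta$. Consider
\begin{equation}\label{e:KPZ}
db+f(\nabla b)\,dt=\eps\Delta b\,dt-\beta\,\jmath_\delta*dW,\qquad b(0)=b_0 .
\end{equation}
Fix $\sigma_0>0$ so small that \eqref{e:HJ} has a smooth solution $b^-$ on $[-\sigma_0,0]$ with $b^-(0)=b_0$. For $b\in\mc X$ let $\hat b$ be equal to $b^-$ for $t<0$ and to $b$ for $t>0$. We denote by $K(\hat b)$ its cost on the time interval $(-\sigma_0,T)$, which is $+\infty$ if $\hat b$ is not a subsolution there.

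\begin{theorem}\label{t:ldp}
Let $\eps\to0$ with $\delta=o(\eps)$ and $\beta=o(\eps\delta^5)$. The solution to \eqref{e:KPZ} satisfies a large deviations principle on $\mc X$ with speed $\eps^2/\beta^2$ and good rate functional $b\mapsto\frac12K(\hat b)$.
\end{theorem}

The condition on $\beta$ is not meant to be optimal. It keeps the noise weak even at the scale $\delta$, so that no renormalization is needed.

\medskip\noindent\textit{Outline of the proofs}

Convexity of $f$ replaces the entropies. It implies that the solution with datum $\min_ig_i$ is almost the minimum of the solutions with data $g_i$. For the $\Gamma$-liminf inequality we decompose $b^\eps(s)$ into narrow parabolas and single out one which is responsible for the value of $b^\eps$ near $(t,x)$. This produces a block, and chains of blocks converge to the curves of Definition~\ref{d:pay}. In the critical case $b^\eps$ is not bounded below, and an entropy dissipation argument is needed to show that its narrow wells are harmless.

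For the $\Gamma$-limsup inequality we plant blocks along finitely many of these curves. A feedback switches the control off when the solution comes close to a smooth subsolution lying just below $b$. No regularity of $b$ and no density theorem is required.

\section{The line energy and a priori bounds}

\begin{lemma}\label{l:rep}
Each $b\in\mc S$ has a unique lower semicontinuous representative satisfying \eqref{e:sub}. It is locally bounded and continuous at almost every point.
\end{lemma}

\begin{proof}
Mollifications of $b$ satisfy \eqref{e:sub}. Hence $b$ satisfies it between any two Lebesgue points, and is therefore locally bounded. Let $z$ be a Lebesgue point and let $A^\pm_\sigma$ be the average of $b$ on the ball of radius $\sigma/2$ centered at $z\pm(\sigma,0)$. For Lebesgue points $z'$ with $|z'-z|\le\sigma/4$ we get $A^+_\sigma-C\sigma\le b(z')\le A^-_\sigma+C\sigma$. Thus $b$ is continuous on the set of its Lebesgue points, and its lower limit along this set is the required representative. Any such representative equals $\lim_{\sigma\to0}A_\sigma^+$ at every $z$, whence uniqueness.
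\end{proof}

In the next lemma we drop $\eps,s,t$ from $U^{\eps,E}_{s,t}$. We let $Y$ be the Brownian motion with generator $\eps\Delta$, run backward in time from $Y_t=x$.

\begin{lemma}\label{l:U}
The following hold for bounded Lipschitz data. Items (ii) and (iii) also hold for data tending to $+\infty$.
\begin{itemize}
\item[(i)] The map $(g,E)\mapsto U^Eg$ is concave.
\item[(ii)] $U^E(\min_{i\le n}g_i)\ge\min_{i\le n}U^Eg_i-\eps\lambda_0^{-1}\log n$.
\item[(iii)] Let $Z_\lambda(x):=\Ex_x\exp\big\{\frac\lambda\eps\big[\int_s^tE(u,Y_u)\,du-g(Y_s)\big]\big\}$. Then
\[
e^{-\lambda_1U^Eg/\eps}\le Z_{\lambda_1},\qquad e^{-\lambda_0U^Eg/\eps}\ge Z_{\lambda_0}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Since $f$ is convex, a convex combination of solutions is a subsolution for the combined control. This gives (i).

Let $B_i$ be the solutions with data $g_i$, let $B:=-\frac{\eps}{\lambda_0}\log\sum_ie^{-\lambda_0B_i/\eps}$, and let $\pi_i:=e^{\lambda_0(B-B_i)/\eps}$. Then $\sum_i\pi_i=1$, $\nabla B=\sum_i\pi_i\nabla B_i$, and
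\[
\mc P_\eps B=-E+f(\nabla B)+\sum_i\pi_i\big[\lambda_0|\nabla B_i-\nabla B|^2-f(\nabla B_i)\big]\le-E .
\]
As $\min_iB_i-\eps\lambda_0^{-1}\log n\le B\le\min_iB_i$, (ii) follows by comparison.

If $b$ solves \eqref{e:ctrl}, then $Z=e^{-\lambda b/\eps}$ solves
\begin{equation}\label{e:CH}
Z_t-\eps\Delta Z=\frac\lambda\eps\big[E+f(\nabla b)-\lambda|\nabla b|^2\big]Z .
\end{equation}
So (iii) follows from the Feynman--Kac formula. Unbounded data are handled by monotone limits.
\end{proof}

\begin{lemma}\label{l:close}
Let $E$ be a compactly supported control on $[0,\tau]\times\R^d$. Suppose that $U^{1,E}_{0,\tau}(|\cdot|^2)\le A$ on a set $G\subset B(X,1)$ of positive measure, and put $\tau_0:=1/(2\lambda_0)$. Then $E$, extended by zero, is a block of size
\[
\big(\tau+\tau_0,\ X,\ A+C-\lambda_0^{-1}\log|G|\big),
\]
where $C$ depends only on $d$ and $\lambda_0$.
\end{lemma}

\begin{proof}
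Let $B$ be the solution at time $\tau+\tau_0$ with initial datum $|\cdot|^2\wedge M$. By Lemma~\ref{l:U}(iii) on $[\tau,\tau+\tau_0]$,
\[
e^{-\lambda_0B(y)}\ge e^{-\lambda_0A}\,|G|\,(4\pi\tau_0)^{-d/2}e^{-(|y-X|^2+1)/(2\tau_0)}
\]
for every $M$. This is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:Phi}]
By comparison, a block followed by a suitable translate of another one is a block, and sizes and costs add. Concatenating many copies of two blocks shows that $\Phi$ is convex. It is nonincreasing in $a$ because $A$ can be increased in \eqref{e:block}. Continuity will follow from convexity and \eqref{e:bounds}.

Given $v$, let $\xi:=\nabla L(v)$. If $B$ solves \eqref{e:ctrl} with $\eps=1$, then
\[
\tilde B(t,y):=B(t,y+vt)-\xi\cdot y-tL(v)
\]
solves the same equation with control $\tilde E(t,y)=E(t,y+vt)$ and Hamiltonian $\tilde f(\zeta)=f(\xi+\zeta)-f(\xi)-v\cdot\zeta$. Since $\lambda_0|\zeta|^2\le\tilde f(\zeta)\le\lambda_1|\zeta|^2$, the bounds of Lemma~\ref{l:U}(iii) apply to $\tilde B$. Note also that, by scaling, $c_*\Lambda(V)^\kappa\le\int V^p$, with a sharp constant at each value of $\Lambda(V)$.

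Consider a block of size $(\tau,\tau v,\tau a)$ and cost $k$. Let $Z$ solve $Z_t=\Delta Z+\lambda_1\tilde EZ$ with $Z(0,y)=e^{-\lambda_1(|y|^2-\xi\cdot y)}$. By \eqref{e:block},
\[
Z(\tau)\ge e^{-\lambda_1\tilde B(\tau)}\ge e^{\lambda_1\tau[L(v)-a]}Z(0).
\]
On the other hand $\frac{d}{dt}\log\|Z\|_2\le\Lambda(\lambda_1\tilde E(t))$. Since $\kappa\ge1$, H\"older's inequality gives
\[
\lambda_1\tau[L(v)-a]\le\int_0^\tau\Big(\frac{\lambda_1^p\|E(t)\|_p^p}{c_*}\Big)^{1/\kappa}dt\le\tau\Big(\frac{\lambda_1^pk}{c_*\tau}\Big)^{1/\kappa}.
\]
This proves the lower bound.

For the upper bound let $e>[L(v)-a]_+$. Choose a Lipschitz, compactly supported $V\ge0$ with $\Lambda(\lambda_0V)>\lambda_0e$ and $\int V^p$ as close as we wish to $c_*\lambda_0^{-d/2}e^\kappa$. On a large ball, $\Delta+\lambda_0V$ has a Dirichlet ground state $w$ with eigenvalue larger than $\lambda_0e$. With the control $V(y-vt)$ and the datum $|\cdot|^2$ we get $e^{-\lambda_0\tilde B(\tau)}\ge c\,e^{\lambda_0e\tau}w$. Hence $B(\tau)\le\tau a+C$ on the unit ball centered at $\tau v$, with $C$ independent of $\tau$. Lemma~\ref{l:close} and $\tau\to\infty$ give $\Phi(v,a)\le\int V^p$.
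\end{proof}

For $\kappa\geq1$ the function $m$ is thus continuous and subadditive. Moreover, \eqref{e:bounds} implies
\begin{equation}\label{e:action}
\tau L(X/\tau)\le A+C\big[\tau+m(\tau,X,A)\big].
\end{equation}

We turn to estimates on the torus, for $\kappa\ge1$. For a positive probability density $\rho$ on $\T^d$ let $R(\rho):=\int|\nabla\sqrt\rho|^2$ and $\Ent(\rho):=\int\rho\log\rho\ge0$. Given $E$, let $h(t):=\eps^{-d}\|E(t)\|_p^p$. The Gagliardo--Nirenberg inequality reads $\|\rho\|_{p'}\le C(1+R(\rho))^{d/2p}$. With the inequalities of H\"older and Jensen it gives
\begin{equation}\label{e:GN}
\begin{gathered}
\int|E(t)|\rho\le Ch(t)^{1/p}\big[\eps^2(1+R(\rho))\big]^{d/2p},\\
\Ent(\rho)\le p\log\|\rho\|_{p'}\le C\log(2+R(\rho)).
\end{gathered}
\end{equation}

\begin{lemma}\label{l:energy}
Let $Z>0$ satisfy $Z_t\le\eps\Delta Z+\frac\lambda\eps(|E|+c)Z$ on the torus, with $\lambda>0$ and $c\ge0$. Then $y:=\frac\eps\lambda\log\|Z\|_2$ and $\rho:=Z^2/\|Z\|_2^2$ satisfy
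\begin{equation}\label{e:energy}
y'\le-\frac{\eps^2}{2\lambda}R(\rho)+c+C_\lambda(1+h).
\end{equation}
In particular,
\begin{equation}\label{e:exp}
\int_{\T^d}\Ex_x\exp\Big\{\frac\lambda\eps\int_s^t|E(u,Y_u)|\,du\Big\}dx\le\exp\Big\{\frac{C_\lambda}\eps\int_s^t(1+h)\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Multiplying by $Z$ we get $y'\le-\eps^2R(\rho)/\lambda+\int|E|\rho+c$. By \eqref{e:GN} and Young's inequality,
\[
\int|E|\rho\le\frac{\eps^2}{2\lambda}(1+R(\rho))+C_\lambda h^{1/\kappa},
\]
and $h^{1/\kappa}\le1+h$. For \eqref{e:exp}, take the solution with $c=0$ and $Z(s)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}, item (i)]
Test the equation with a cutoff in time. Since $f\ge\lambda_0|\cdot|^2$, the gradients $\nabla b^\eps$ are bounded in $L^2_{\rm loc}(\Omega)$. Then $b^\eps_t$ is bounded in $L^1_{\rm loc}((0,T);H^{-k}(\T^d))$ for large $k$, and the Aubin--Lions--Simon lemma \cite{Si} applies.
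\end{proof}

\section{The $\Gamma$-liminf inequality}

In this section $\kappa\ge1$. We consider a sequence $b^\eps\to b$ in $\mc X$ with $K_\eps(b^\eps)$ bounded, and we put $E^\eps:=-\mc P_\eps b^\eps$ and $h_\eps(t):=\eps^{-d}\|E^\eps(t)\|_p^p$. For every $v$,
\begin{equation}\label{e:lin}
b^\eps_t+v\cdot\nabla b^\eps-\eps\Delta b^\eps\le L(v)+|E^\eps| ,
\end{equation}
so that $b\in\mc S$. Passing to a subsequence, we may assume that $\eps^{-d}|E^\eps|^pdt\,dx$ converges vaguely to a finite measure $\mu$, and that $b^\eps(t)\to b(t)$ in $L^1(\T^d)$ for a.e.\ $t$. A time $s$ is \emph{regular} if $\mu(\{s\}\times\T^d)=0$. Constants may depend on the bound on $K_\eps(b^\eps)$.

\begin{lemma}\label{l:wells}
Let $s$ be regular and let $\psi\in C^\infty(\T^d)$ satisfy $\psi\le b(s)$. For every $\lambda>0$,
\[
\varlimsup_{\eps\to0}\ \eps\log\int_{\T^d}e^{\lambda(\psi-b^\eps(s))/\eps}\,dx\le0 .
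\]
\end{lemma}

\begin{proof}
\textit{Step 1.} Fix $\eta>0$. We claim that if $\sigma$ is small, and then $\eps$ is small, we have
\begin{equation}\label{e:ent}
\int(\psi-b^\eps(u))\rho\le2\eta+C_\eta\,\eps\Ent(\rho)
\end{equation}
for all $u\in[s-\sigma,s]$ and all smooth positive probability densities $\rho$.

For $|v|\le1$ let $\rho_t$ solve $\partial_t\rho_t+v\cdot\nabla\rho_t=\eps\Delta\rho_t$ with $\rho_u=\rho$. Then
\begin{align*}
\frac d{dt}\int b^\eps\rho_t&=\int\rho_t\big[(v-2\eps\nabla\log\rho_t)\cdot\nabla b^\eps-f(\nabla b^\eps)-E^\eps\big]\\
&\le C+C\eps^2R(\rho_t)+\int|E^\eps|\rho_t .
\end{align*}
The dissipation of entropy gives $4\eps\int_u^tR(\rho_{t'})\,dt'\le\Ent(\rho)$. Since $\frac1p+\frac d{2p}\le1$, we can integrate \eqref{e:GN} in time by H\"older's inequality. For $t\in[s+\sigma,s+2\sigma]$ we obtain
\[
\int b^\eps(t)\rho_t\le\int b^\eps(u)\rho+C\sigma+C\eps\Ent(\rho)+C\big[\eps^2+\eps\Ent(\rho)\big]^{d/2p}.
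\]
Average this over such $t$ and over $|v|\le1$. The averaged space-time density is at most $C\sigma^{-d-1}$. Hence on the left we may replace $b^\eps$ by $b$, with an error that vanishes as $\eps\to0$ uniformly in $\rho$ and $u$. By lower semicontinuity, $b\ge\psi-\eta$ on $[s,s+2\sigma]\times\T^d$ for small $\sigma$. Also $|\int\psi\rho_t-\int\psi\rho|\le C_\psi\sigma$. Young's inequality now gives \eqref{e:ent}.

\smallskip\noindent\textit{Step 2.} By H\"older's inequality it suffices to prove the lemma for large $\lambda$. For $\lambda\ge2\lambda_1$, the function $Z:=e^{\lambda(\psi-b^\eps)/\eps}$ satisfies the hypothesis of Lemma~\ref{l:energy} with $c=C_\psi$. Let $y$ and $\rho$ be as in that lemma. The inequality $\Ent(\rho)\ge0$ means $y\le\int(\psi-b^\eps)\rho$. By \eqref{e:ent} and \eqref{e:GN},
\[
y\le2\eta+C_\eta\,\eps\log(2+R(\rho))\qquad\text{on }[s-\sigma,s].
\]
So for small $\eps$ we have $R(\rho)\ge\frac12e^{c_\eta y/\eps}$ whenever $y\ge3\eta$, with $c_\eta>0$.

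By \eqref{e:energy}, the function $z(u):=y(u)-C\int_{s-\sigma}^u(1+h_\eps)$ is nonincreasing, for some $C$ independent of $\eta$ and $\sigma$. Suppose that $z(s)\ge3\eta$. Then on all of $[s-\sigma,s]$
\[
z'\le-\frac{\eps^2}{4\lambda}e^{c_\eta z/\eps},\qquad\text{so that}\qquad e^{-c_\eta z(s)/\eps}\ge\frac{c_\eta\eps\sigma}{4\lambda}.
\]
This is impossible for small $\eps$. Therefore
\[
\varlimsup_{\eps\to0}y(s)\le3\eta+C\sigma+C\mu([s-\sigma,s]\times\T^d).
\]
Let $\sigma\to0$ and then $\eta\to0$.
\end{proof}

For $\theta\in[1,2)$, consider the following condition on a subsolution $b$ and a finite measure $\mu$.

\begin{itemize}
\item[$(\mathrm C_\theta)$] For each compact interval $I\subset(0,T)$ and each $r\in(0,1/4)$ there is $\tau>0$ with this property. If $s<t$ are in $I$, $s$ is regular, $t-s<\tau$ and $x\in\R^d$, then for some $y$ with $|y-x|\le r$
\[
m\big(t-s,\ x-y,\ \theta[b(t,x)-b(s,y)]\big)\le\theta^p\mu\big((s,t]\times\bar B(x,r)\big).
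\]
\end{itemize}

\begin{lemma}\label{l:local}
The limits $b$ and $\mu$ satisfy $(\mathrm C_\theta)$ for every $\theta\in(1,2)$.
\end{lemma}

\begin{proof}
Let $|b|\le M_0-1$ for times in a neighborhood of $I$, and put $\delta:=1-1/\theta$. The number $\tau$ will depend only on $M_0$, $r$, $\theta$ and the bound on the cost. Take $s,t,x$ as in $(\mathrm C_\theta)$, a smooth periodic $\psi$ with $-M_0\le\psi\le b(s)$, and $\eta\in(0,1/3)$.

Choose $t'>t$ with $t'-s<\tau$, $t'-t<\eta\wedge(r/8)$, and $b^\eps(t')\to b(t')$ in $L^1$. Let $B:=B(x,t'-t)$. If $t'$ is close to $t$, then \eqref{e:sub} gives $b(t')\le b(t,x)+\eta$ on $B$. We say that a property holds on \emph{most} of $B$ if it fails on a set whose measure vanishes with $\eps$. Thus $b^\eps(t')\le b(t,x)+2\eta$ on most of $B$. Below, $U^E$ stands for $U^{\eps,E}_{s,t'}$.

Let $\mc A$ be the event that $Y$ leaves $B(x,r/4)$ during $[s,t']$. For starting points in $B$,
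\begin{equation}\label{e:exit}
\mathbb P(\mc A)\le Ce^{-cr^2/(\tau\eps)}.
\end{equation}

\smallskip\noindent\textit{Step 1: localization.} Let $0\le\zeta\le1$ be a smooth function on $\R^d$, equal to $1$ on $B(x,r/4)$ and supported in $B(x,r)$. Set
\[
E_1:=\theta\zeta(E^\eps)_+,\qquad E_2:=\delta^{-1}(1-\zeta)(E^\eps)_+,\qquad D:=(\psi-b^\eps(s))_+ .
\]
By comparison and Lemma~\ref{l:U}(i),
\[
b^\eps(t')\ge\theta^{-1}U^{E_1}(\theta\psi)+\delta\,U^{E_2}(-D/\delta).
\]
Apply Lemma~\ref{l:U}(iii) to the last term and integrate over $B$. Off $\mc A$ the control $E_2$ does not contribute. By Lemma~\ref{l:wells}, $\int_{\T^d}e^{\lambda D/\eps}\le e^{o(1)/\eps}$ for every $\lambda$. On $\mc A$ we use H\"older's inequality with three factors, together with \eqref{e:exp} and \eqref{e:exit}. This gives
\[
\int_B e^{-\lambda_1U^{E_2}(-D/\delta)/\eps}\le e^{o(1)/\eps}\Big(1+Ce^{(C_\theta-cr^2/\tau)/(3\eps)}\Big).
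\]
If $\tau$ is small, it follows that $U^{E_2}(-D/\delta)\ge-\eta$ on most of $B$. Hence, on most of $B$,
\begin{equation}\label{e:low}
U^{E_1}(\theta\psi)\le\theta[b(t,x)+3\eta]\le2M_0 .
\end{equation}

\smallskip\noindent\textit{Step 2: choice of a starting point.} Let $y_1,\dots,y_n$ be the points of $\eps\mathbb Z^d\cap B(x,r)$, so that $n\le C\eps^{-d}$, and let $g_i:=\theta\psi(y_i)+|\cdot-y_i|^2/\eps$. Given $M>0$, let $g_0$ be Lipschitz with values in $[-2M_0,M]$, equal to $M$ on $B(x,r/4)$ and to $-2M_0$ outside $B(x,r/2)$. Then $\theta\psi\ge\min_{0\le i\le n}g_i-C_\psi\eps$. By Lemma~\ref{l:U}(ii),
\[
U^{E_1}(\theta\psi)\ge\min_{0\le i\le n}U^{E_1}g_i-o(1).
\]
By Lemma~\ref{l:U}(iii), the Cauchy--Schwarz inequality, \eqref{e:exp} and \eqref{e:exit},
\[
\int_Be^{-\lambda_1U^{E_1}g_0/\eps}\le e^{C/\eps}\Big(e^{-2\lambda_1M/\eps}+Ce^{(4\lambda_1M_0-cr^2/\tau)/\eps}\Big)^{1/2}.
\]
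Taking $M$ large and $\tau$ small, we get $U^{E_1}g_0\ge2M_0+1$ on most of $B$. So on most of $B$ the index $0$ is not responsible for \eqref{e:low}. By the pigeonhole principle there are $i\ge1$, a point $x^\eps\in B$, and a subset of $B(x^\eps,\eps)$ of measure at least $c\eps^{2d}$ on which
\[
U^{E_1}\big(|\cdot-y_i|^2/\eps\big)\le A^\eps:=\theta[b(t,x)-\psi(y_i)+3\eta]+o(1).
\]

\smallskip\noindent\textit{Step 3: the block.} Dilate time, space and height by $1/\eps$ around $(s,y_i)$. By Lemma~\ref{l:close}, $E_1$ becomes a block of size
\[
\eps^{-1}\big(t'-s+o(1),\ x^\eps-y_i,\ A^\eps+o(1)\big)
\]
and of cost at most $\eps^{-1}\theta^p\,\eps^{-d}\int_s^{t'}\!\int_{B(x,r)}|E^\eps|^p$. Along a subsequence, $x^\eps\to x'$ and $y_i\to y$. By \eqref{e:Phi},
\[
m\big(t'-s,\ x'-y,\ \theta[b(t,x)-\psi(y)+3\eta]\big)\le\theta^p\mu\big([s,t']\times\bar B(x,r)\big).
\]
Let $\eta\to0$, so that $(t',x')\to(t,x)$. Finally, let $\psi=\psi_k$ increase to $b(s)$. If the corresponding points converge, $y^k\to y$, then $\varliminf_k\psi_k(y^k)\ge b(s,y)$. Since $m$ is continuous and nonincreasing in its last argument, and $s$ is regular, $(\mathrm C_\theta)$ follows.
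\end{proof}

\begin{lemma}\label{l:chain}
Let $b\in\mc S$ and let $\mu$ be a finite measure. If $(\mathrm C_{\theta_n})$ holds for a sequence $\theta_n\to1$ in $[1,2)$, then $\mu$ pays for $b$.
\end{lemma}

\begin{proof}
Fix $(t,x)$ and let $r_n\to0$. Choose an increasing sequence of finite sets $\Pi_n\subset(0,t)$ of regular times, whose union $\Pi$ is dense. Take them so fine that $(\mathrm C_{\theta_n})$, with $r=r_n$, applies to consecutive elements of $\Pi_n\cup\{t\}$. Starting from $(t,x)$ and going backward, we obtain a polygonal curve $\gamma^n$. Put $\ell^n_s:=b(s,\gamma^n_s)$. By subadditivity, for $s<s'$ in $\Pi_n\cup\{t\}$,
\[
m\big(s'-s,\ \gamma^n_{s'}-\gamma^n_s,\ \theta_n[\ell^n_{s'}-\ell^n_s]\big)\le\theta_n^p\,\mu\big\{(u,y):s<u\le s',\ \dist(y,\gamma^n_u)\le2r_n\big\}.
\]
Summing \eqref{e:action} over the steps shows that $\gamma^n$ is bounded in $H^1([s,t])$ for each $s>0$. Along a subsequence, $\gamma^n\to\gamma\in H^1_{\rm loc}$ locally uniformly, and $\ell^n_s\to\ell_s$ for all $s\in\Pi\cup\{t\}$. Note that $\ell_t=b(t,x)$. For $s<s'$ in $\Pi\cup\{t\}$ we get
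\[
m\big(s'-s,\ \gamma_{s'}-\gamma_s,\ \ell_{s'}-\ell_s\big)\le\mu\big(\gamma(s,s']\big).
\]
For $0<u<s$ with $s\in\Pi$, lower semicontinuity and \eqref{e:sub} give
\[
b(s,\gamma_s)\le\ell_s\le b(u,\gamma_u)+\int_u^sL(\dot\gamma).
\]
Hence $\ell_s\to b(u,\gamma_u)$ as $s\downarrow u$ in $\Pi$. Approximating any two times from the right, and keeping $s'=t$ if that is one of them, we obtain \eqref{e:pay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}: $\Gamma$-liminf inequality]
Pass to a subsequence along which the lower limit of $K_\eps(b^\eps)$, which we may assume finite, is attained. By Lemmas~\ref{l:local} and \ref{l:chain}, $\mu$ pays for $b$. Hence $K(b)\le\mu(\Omega)\le\lim K_\eps(b^\eps)$.
\end{proof}

\section{The $\Gamma$-limsup inequality}

Fix a dense sequence $z_i=(t_i,x_i)$ in $\Omega$.

\begin{proposition}\label{p:rec}
Let $\kappa\ge1$ and let $\mu$ pay for $b\in\mc S$. Let $\gamma^i$ be curves as in Definition~\ref{d:pay} ending at $z_i$, and let $\mc N$ be the union of their graphs. Given $0<s_0<s_1<T$ and $\eta>0$, there are smooth functions $b^\eps$ on $[s_0,\infty)\times\T^d$ such that
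\[
\varlimsup_{\eps\to0}\int_{s_0}^{s_1}\!\!\int|b^\eps-b|\le C\eta,\qquad
\varlimsup_{\eps\to0}\ \eps^{-d}\int_{s_0}^\infty\!\!\int|\mc P_\eps b^\eps|^p\le\mu(\mc N)+\eta ,
\]
where $C$ depends only on $T$. Moreover, $\nabla b^\eps$ and $\nabla\mc P_\eps b^\eps$ are $O(1/\eps)$ in the uniform norm. If $b$ is continuous for times near $s_0$, then $\|b^\eps(s_0)-b(s_0)\|_\infty\le C\eta$.
\end{proposition}

\begin{proof}
\textit{Step 1: a barrier.} Let $\jmath$ be a smooth probability density supported in $\{1\le u\le2,\ |y|\le1\}$. For small $\sigma$ and $t\in[s_0,s_1]$ define
\[
\underline b(t,x):=\int b(t+\sigma u,x+\sigma y)\,\jmath(u,y)\,du\,dy-\eta\,(2+t-s_0).
\]
This function is smooth and $\underline b_t+f(\nabla\underline b)\le-\eta$, so that $\mc P_\eps\underline b\le0$ for small $\eps$. We fix $\sigma$ so small that $\underline b\le b-\eta$ everywhere, which is possible by \eqref{e:sub}, and that $\|b-\underline b\|_{L^1}\le C\eta$. If $b$ is continuous near time $s_0$, we also require $\|b(s_0)-\underline b(s_0)\|_\infty\le C\eta$.

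\smallskip\noindent\textit{Step 2: a finite forest.} Let $M_1$ be the supremum of $b$ for times in $[s_0,s_1]$, and
\[
\bar b(t,x):=M_1\wedge\min_{i\le n,\ s_0<t_i<t}\Big\{b(z_i)+\frac{\dist(x,x_i)^2}{4\lambda_0(t-t_i)}\Big\}.
\]
As $n\to\infty$, $\bar b$ decreases to a limit which is at most $b$ at the continuity points of $b$. Fix $n$ such that $\int_{s_0}^{s_1}\!\int(\bar b-b)_+\le\eta$.

Take in turn the indices $i\le n$ with $s_0<t_i<s_1$. Follow $\gamma^i$ backward from $z_i$ until it reaches time $s_0$ or first meets, on the torus, an arc already retained, and retain this arc. The arcs are disjoint once their initial points are removed. Cut them into finitely many \emph{edges}, in such a way that the points $z_i$ and the junctions are among the vertices. Make the edges so short that $\underline b$ oscillates by at most $\eta/4$ on a neighborhood of the chord of each edge. Every vertex after time $s_0$ is the final point of exactly one edge.

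For an edge $e$ from $z$ to $z'$, let $\tau_e$ be its duration, $\tau_ev_e$ its displacement, and $\tau_ea_e:=b(z')-b(z)$. By \eqref{e:pay},
\begin{equation}\label{e:forest}
\sum_e\tau_e\Phi(v_e,a_e)\le\mu(\mc N).
\end{equation}

\smallskip\noindent\textit{Step 3: the control.} Let $\eta'>0$ be small. For each edge choose a block, of size $(\tau,X,A)$ and cost $k$, with
\[
|(X,A)/\tau-(v_e,a_e)|\le\eta',\qquad k/\tau\le\Phi(v_e,a_e)+\eta' .
\]
We attach to each vertex a \emph{state} $(t,x,\ell)$, made of a time, a position and a level. A vertex $z$ at time $s_0$ has the state $(z,b(z))$. Along an edge $e$ we start from the state of its initial vertex and place $\lfloor\tau_e/(\eps\tau)\rfloor$ consecutive copies of the block, contracted by $\eps$. Each copy adds $\eps(\tau,X,A)$ to the state, and the last one defines the state of the final vertex. All the states met along $e$ are within $T\eta'+O(\eps)$ of the segment joining $(z,b(z))$ to $(z',b(z'))$. Hence, for small $\eta'$ and $\eps$, a copy with control $F$ which starts at level $\ell$ satisfies
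\begin{equation}\label{e:level}
\ell-\int\|F(t)\|_\infty\,dt\ge\underline b+\eta/2\qquad\text{on the support of }F .
\end{equation}
Here we used $b\ge\underline b+\eta$ at the vertices, and the fact that the integral is $O(\eps)$.

Each copy satisfies $\eps^{-d}\iint F^p=\eps k$. By \eqref{e:forest}, for $\eta'$ small there is a smooth periodic $E\ge0$ that dominates all the copies, vanishes from some time before $s_1$ on, and satisfies $\eps^{-d}\iint E^p\le\mu(\mc N)+\eta$. As there are finitely many types of blocks, we can take $E=O(1)$ and $\nabla E=O(1/\eps)$.

\smallskip\noindent\textit{Step 4: the feedback.} Let $\chi:\R\to[0,1]$ be smooth and nondecreasing, with $\chi(0)=0$ and $\chi(\eta/2)=1$. Define $b^\eps$ by
\begin{equation}\label{e:feed}
\mc P_\eps b^\eps+E\,\chi(b^\eps-\underline b)=0,\qquad b^\eps(s_0)=\underline b(s_0).
\end{equation}
The zero order term is nondecreasing in $b^\eps$, so the comparison principle holds. The maximum principle for the differentiated equation gives $\nabla b^\eps=O(1/\eps)$. Hence \eqref{e:feed} has a global smooth solution \cite{LSU}, and $\nabla\mc P_\eps b^\eps=O(1/\eps)$. Since $|\mc P_\eps b^\eps|\le E$, the bound on the cost holds. Since $\underline b$ is a subsolution to \eqref{e:feed} and $M_1$ is a supersolution, $\underline b\le b^\eps\le M_1$ on $[s_0,s_1]$.

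We claim that every state $(t,x,\ell)$ met in Step 3 satisfies
\begin{equation}\label{e:state}
b^\eps(t)\le\ell+|\cdot-x|^2/\eps\qquad\text{on }\R^d .
\end{equation}
At time $s_0$ this holds for small $\eps$, because $\underline b\le b-\eta$. Suppose that it holds at the start of a copy with control $F$. Let $B$ solve \eqref{e:ctrl} on $\R^d$ with control $F$ and datum $\ell+(|\cdot-x|^2/\eps)\wedge M$, where $M$ is so large that this datum lies above $b^\eps(t)$. Then $B\ge\ell-\int\|F\|_\infty$, and \eqref{e:level} gives $\chi(B-\underline b)=1$ on the support of $F$. As $E\ge F$, the function $B$ is a supersolution to \eqref{e:feed}. Thus $b^\eps\le B$, and \eqref{e:block} yields \eqref{e:state} at the end of the copy. The claim follows by induction.

Finally, $\mc P_\eps b^\eps\le0$. So \eqref{e:state} and Lemma~\ref{l:U}(iii) with zero control imply, for $t'>t$,
\[
b^\eps(t',x')\le\ell+\frac{\dist(x',x)^2}{4\lambda_0(t'-t)}+o(1).
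\]
Apply this to the states of the vertices $z_i$. By dominated convergence, for $\eta'$ small, $\varlimsup_\eps\int_{s_0}^{s_1}\!\int(b^\eps-\bar b)_+\le\eta$. Together with $b^\eps\ge\underline b$, this proves the $L^1$ bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}: conclusion]
Apply Proposition~\ref{p:rec} and translate time by $s_0$. Let $\eta\to0$, $s_0\to0$ and $s_1\to T$. A diagonal argument gives $b^\eps\to b$ in $\mc X$ with $\varlimsup K_\eps(b^\eps)\le\mu(\mc N)$. Minimizing over $\mu$ proves (ii).

Combining this with the $\Gamma$-liminf inequality, we also see that $K(b)\le\mu(\mc N)$ for every $\mu$ that pays for $b$. A limit point $\mu$ as in (iii) pays for $b$ by Lemmas~\ref{l:local} and \ref{l:chain}, and $\mu(\Omega)\le K(b)$. Hence $\mu(\mc N)=\mu(\Omega)=K(b)$, which is (iii).

The inequality in (iv) follows from \eqref{e:pay} with $s'=t$ and the lower bound in \eqref{e:bounds}. So $K(b)=0$ implies $b\in\mc V$. Conversely, let $b\in\mc V$. Joining Hopf--Lax minimizers backward in time, we get curves along which the increments of $b$ equal $\int L(\dot\gamma)$. By Jensen's inequality and \eqref{e:bounds} they satisfy \eqref{e:pay} with $\mu=0$.
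\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:formula}]
The function $\varphi_b$ is Borel, and it is finite everywhere because $b$ is locally Lipschitz. The sums of $\varphi_b(t,\cdot)$ over Borel sets are Lebesgue measurable in $t$, since their superlevel sets are projections of Borel sets.

Let $\mu$ pay for $b$, and put $G(t):=\mu((0,t]\times\T^d)$. The curves ending at finitely many distinct points $(t,x_j)$ have disjoint graphs over $(s,t]$ when $s$ is close to $t$. So \eqref{e:pay} gives $\sum_j\varphi_b(t,x_j)\le G'(t)$ whenever $G'(t)$ exists. Integrating in $t$, we find that the integral in the statement is at most $K(b)$.

Conversely, suppose that the measure $\nu:=dt\sum_x\varphi_b(t,x)\delta_x$ is finite. By Lemma~\ref{l:chain} it suffices to check $(\mathrm C_1)$ for $b$ and $\nu$. Fix $I$, $r$, $x$ and $s<t$ in $I$, and put $\vartheta(u):=\sum_{y\in\bar B(x,r)}\varphi_b(u,y)$. Given $\eta\in(0,1)$, choose a lower semicontinuous $\Theta$ with values in $(0,+\infty]$ such that $\Theta\ge\vartheta$, with strict inequality where $\vartheta$ is finite, and $\int_s^t\Theta\le\int_s^t\vartheta+\eta$. Let $\mc R$ consist of $(t,x)$ and of the points $(u,y)$ with $s\le u<t$ and
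\[
m\big(t-u,\ x-y,\ b(t,x)-b(u,y)\big)\le\int_u^t\Theta .
\]
By \eqref{e:action}, such points satisfy $|x-y|^2\le C(t-u)$, with $C$ depending only on $b$, $I$ and $\nu(\Omega)$. Hence $\mc R$ is compact, and $|x-y|\le r$ on $\mc R$ if $t-s$ is small.

Let $(u,y)\in\mc R$ have minimal time, and suppose $u>s$. We have $\varphi_b(u,y)<\Theta(u)$. As $\Theta$ is lower semicontinuous, there are $u'\in(s,u)$ and $y'$ such that
\[
m\big(u-u',\ y-y',\ b(u,y)-b(u',y')\big)\le\int_{u'}^u\Theta .
\]
By subadditivity $(u',y')\in\mc R$, a contradiction. Thus $u=s$, and letting $\eta\to0$ we obtain $(\mathrm C_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:other}]
If $b^\eps\to b$ and $J_\eps(b^\eps)\to0$, then $b\in\mc S$ by \eqref{e:lin}. If $\kappa\ge1$, $\alpha>d$ and $J_\eps(b^\eps)=O(\eps^\alpha)$, then $b\in\mc V$ by Theorem~\ref{t:main}. A viscosity solution is recovered at zero cost by solving \eqref{e:ctrl} with $E=0$ from smooth approximations of $b(s_0)$ and translating time, with $s_0\to0$.

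It remains to recover an arbitrary $b\in\mc S$. Repeat the proof of Proposition~\ref{p:rec} with the constant curves $\gamma^i\equiv x_i$, so that $v_e=0$. If $\kappa\ge1$, the sum in \eqref{e:forest} is finite. Hence $J_\eps(b^\eps)=O(\eps^d)$, which settles the case $\alpha<d$.

If $\kappa<1$, we use blocks depending on $\eps$. Let $w\le1$ be the positive Dirichlet ground state of the unit ball, with eigenvalue $\lambda_D$. Let $V\ge0$ be smooth and compactly supported, with $\lambda_0V\ge\lambda_D+1$ on that ball. Apply the control $n^2V(ny)$ for a time $q/n^2$ to the datum $|\cdot|^2$, with $\eps=1$. By \eqref{e:CH}, the solution $B$ satisfies $e^{-\lambda_0B}\ge e^{-\lambda_0+q}w(ny)$ at the final time. Thus $B\le C-q/\lambda_0$ on $B(0,1/(2n))$.

Given $a\in\R$, take $q=C(a)\log n$ with $C(a)$ large. For large $n$, Lemma~\ref{l:close} provides a block $F$ of size $(\tau,0,a\tau)$ with $\tau\in[\tau_0,\tau_0+1]$. Its support lies in a fixed ball, $\int\|F(t)\|_\infty dt=O(\log n)$, and its cost is $O(n^{2(\kappa-1)}\log n)$. Choose $n=\eps^{-N}$. The integral in \eqref{e:level} is then $O(\eps\log(1/\eps))$, so Steps 3 and 4 apply, apart from the bounds on $E$ and on the gradients, which are not needed here. For large $N$ we get $J_\eps(b^\eps)=o(\eps^\alpha)$.
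\end{proof}

\appendix
\section{Large deviations for the two-dimensional KPZ equation}\label{s:A}

Here we prove Theorem~\ref{t:ldp}, so $d=p=2$. Put $w:=\beta\,\jmath_\delta*W$ and $N:=\sup_{t\le T}\|w(t)\|_{C^2}$. By the embedding $H^4\subset C^2$ and Doob's inequality, $\Ex N^2\le C\beta^2\delta^{-10}$. Hence $N/\eps\to0$ in probability.

For $E\in L^2(\Omega)$ let $b^E$ solve \eqref{e:KPZ} with the additional forcing $-\jmath_\delta*E$. Equivalently, $u:=b^E+w$ solves
\begin{equation}\label{e:u}
u_t+f(\nabla u-\nabla w)-\eps\Delta u=-\jmath_\delta*E-\eps\Delta w,\qquad u(0)=b_0 .
\end{equation}
For almost every realization this equation has a unique global solution, which is smooth in $x$. Indeed $\nabla f$ grows linearly, so the maximum principle bounds $\nabla u$. Let $F$ be bounded and continuous on $\mc X$, and let $b^0$ be the solution to \eqref{e:KPZ}. The variational representation of \cite{BD} states that
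\begin{equation}\label{e:BD}
-\frac{\beta^2}{\eps^2}\log\Ex\,e^{-\eps^2\beta^{-2}F(b^0)}=\inf_E\ \Ex\Big[F(b^E)+\frac{\|E\|_{L^2}^2}{2\eps^2}\Big],
\end{equation}
where the infimum is over predictable controls. By \cite[Theorem~1.2.3]{DE}, it suffices to prove that the rate functional has compact sublevel sets and that \eqref{e:BD} converges to
\[
\mc F:=\inf_b\Big\{F(b)+\tfrac12K(\hat b)\Big\}.
\]

\medskip\noindent\textit{Lower bound.} Consider deterministic sequences $w$ and $E$ with $N=o(\eps)$ and $\|E\|_{L^2}\le C\eps$. We show that $b^E$ is precompact in $\mc X$, and that along any subsequence converging to some $b$ we have $K(\hat b)\le\varliminf\eps^{-2}\|E\|_{L^2}^2$. Since $F$ is bounded and $N/\eps\to0$ in probability, this implies that the lower limit of \eqref{e:BD} is at least $\mc F$.

The function $Z=e^{-2\lambda_1u/\eps}$ satisfies the hypothesis of Lemma~\ref{l:energy}, with control $\jmath_\delta*E$ and a bounded $c$. By Jensen's inequality, $\int u(t)_-\le C$ for all $t$. Integrating \eqref{e:u}, we then get $\int|u(t)|\le C$ and $\|\nabla u\|_{L^2}\le C$. Therefore
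\[
\|\mc P_\eps u\|_{L^2}\le\|E\|_{L^2}+CN\big(1+\|\nabla u\|_{L^2}\big)=\|E\|_{L^2}+o(\eps).
\]
Extend $u$ to $[-\sigma_0,0]$ as $b^-+\eps b^1$, where
\[
b^1_t+\nabla f(\nabla b^-)\cdot\nabla b^1=\Delta b^-,\qquad b^1(0)=0 .
\]
Then $\mc P_\eps u=O(\eps^2)$ for $t<0$. The extended function is $H^1$ in time with values in $C^2(\T^2)$, so it can be replaced by a smooth one with an arbitrarily small change in its cost. Items (i) and (ii) of Theorem~\ref{t:main}, on $(-\sigma_0,T)$, give the claim.

\medskip\noindent\textit{Upper bound.} Let $K(\hat b)<\infty$. Apply Proposition~\ref{p:rec} to $\hat b$, with an almost optimal $\mu$ and with $s_0\in(-\sigma_0,0)$. Translate time so that $s_0$ becomes $0$, and use in \eqref{e:BD} the deterministic control $E:=-\mc P_\eps b^\eps$. Since $\nabla b^\eps$ and $\nabla E$ are $O(1/\eps)$, the function $b^\eps$ solves the equation in \eqref{e:u} up to a uniform error $O(\delta/\eps+N/\eps+N^2)$. Its initial datum differs from $b_0$ by at most $C(\eta+|s_0|)$. By comparison,
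\[
\|b^E-b^\eps\|_\infty\le C(\eta+|s_0|)+o(1)\qquad\text{in probability}.
\]
Let $\eps\to0$, and then $\eta\to0$, $s_0\to0$ and $s_1\to T$. The upper limit of \eqref{e:BD} is at most $F(b)+\frac12K(\hat b)$, and hence at most $\mc F$.

\medskip\noindent\textit{Compact sublevel sets.} The same construction with $w=0$, and a diagonal argument, show that each $b$ with $K(\hat b)<\infty$ is a limit of solutions $b^E$ with $\varlimsup\eps^{-2}\|E\|_{L^2}^2\le K(\hat b)$. Given a sequence in a sublevel set, approximate its $n$-th term in this way within $1/n$, with $\eps\le1/n$. The claim proven for the lower bound then yields a limit point in the same sublevel set. \qed

\end{document}
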